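# Optimal approximation of independent sets in bounded-degree graphs and of edge-colored clustering in bounded rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $O(d/\log^2 d)$-approximation for maximum-weight independent set in graphs of maximum degree $d$. This matches the known hardness up to a constant factor, and it bounds the integrality gap of the Lovász theta function by the same quantity. Independent set and vertex cover in bounded degree are special cases of edge-colored clustering in bounded rank, and we also settle the approximability of the general problem. In rank $r$, the threshold for minimization is $2-(1+o(1))\ln\ln r/\ln r$ under the Unique Games Conjecture, and the threshold for maximization is $r$.

## 1. Introduction

An instance of *edge-colored clustering* (ECC) is a weighted hypergraph of rank $r$ in which every edge has one of $k$ colors. A coloring of the nodes *satisfies* an edge if all its nodes receive the edge's color. MinECC minimizes the violated weight, and MaxECC maximizes the satisfied weight. We write all approximation ratios as numbers at least 1.

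Veldt [22] rounded the natural LP for MinECC with ratio $\min\{2-2/k,\ 2-2/(r+1)\}$, which equals its integrality gap. He asked whether other techniques can do better for fixed $r$ or $k$. He also showed that vertex cover and independent set in graphs of maximum degree $d$ are instances of MinECC and MaxECC of rank $d$, with every node in two edges.

For vertex cover, the threshold under the Unique Games Conjecture (UGC) is $2-(2+o(1))\ln\ln d/\ln d$ [14, 3]. We determine the thresholds of the other three problems.

### Independent set

The previous best results were as follows.

- In time polynomial in both the graph size and $d$, the ratio was $O(d\log\log d/\log d)$, due to Alon and Kahale [2], Halperin [14] and Halldórsson (see [5]).
- Bansal, Gupta and Guruganesh [5], building on work of Bansal, obtained $d\cdot\mathrm{poly}(\log\log d)/\log^2 d$ in time $2^{O(d)}\mathrm{poly}(|V|)$.
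- The same paper bounded the integrality gap of the theta function by $O(d(\log\log d/\log d)^{3/2})$. That proof is non-constructive, and a matching algorithm was left open.
- For large constant $d$, some ratio $\Omega(d/\log^2 d)$ is NP-hard under randomized reductions. Austrin, Khot and Safra [3] proved this under the UGC, and Bhangale and Khot [7] removed the assumption.

For weights $w\ge0$, the theta function $\vartheta(G,w)$ is the maximum of $\sum_v w_vx_v$ over vectors $a_0$ and $(a_v)_{v\in V}$ satisfying
$$\|a_0\|=1,\qquad x_v=\|a_v\|^2=\langle a_0,a_v\rangle,\qquad \langle a_u,a_v\rangle=0\ \text{ for }uv\in E. \tag{1}$$
It is at least the weight of every independent set.

**Theorem 1.** There are an absolute constant $c>0$ and a randomized polynomial-time algorithm that, given a weighted graph $G$ of maximum degree $d\ge2$, returns an independent set of expected weight at least
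$$c\,\frac{\ln^2 d}{d}\,\vartheta(G,w).$$

The degree $d$ need not be constant. The critical case is that of graphs with vector chromatic number about $\log d$. These may contain cliques of that order, so the recently announced Ajtai–Erdős–Komlós–Szemerédi bound for fixed clique size [21] does not cover them.

### Edge-colored clustering

For MinECC with arbitrarily many colors, the best ratio was $2-2/(r+1)$, and the best UGC-hardness was $2-(2+o(1))\ln\ln r/\ln r$ [22]. Neither is tight.

Our result also applies to MIN $r$-SAT, which asks to minimize the weight of satisfied clauses of length at most $r$. The previous general ratio there was $2(1-2^{-r})$ [6], with improvements for $r=2,3$ [4].

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $\bar\Phi=1-\Phi$. Put
$$\Delta_r=\min_{t\ge0}\Big\{2\bar\Phi(t)+\frac{t^2}{2\ln r}\Big\}=\frac{\ln\ln r-\frac12\ln\ln\ln r+1-\frac12\ln\pi+o(1)}{\ln r}.$$

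**Theorem 2.**

(a) There is a constant $C$ such that, for all large $r$, MinECC in rank $r$ has a randomized polynomial-time algorithm with ratio $2-\Delta_r+C\Delta_r^2$. Under the UGC, ratio $2-\Delta_r-C\Delta_r^2$ is NP-hard. Both statements also hold for MIN $r$-SAT.

(b) For every $r\ge2$, MinECC in rank $r$ has a randomized polynomial-time algorithm whose ratio is a constant strictly below $2-2/(r+1)$.

(c) Under the UGC, for every $k\ge3$ and $\varepsilon>0$ there is an $r$ such that ratio $2-2/k-\varepsilon$ is NP-hard with $k$ colors and rank $r$.

Thus Veldt's bound in terms of $r$ is never optimal, while his bound in terms of $k$ is. Part (c) can also be derived from [16]. A proof of the UGC has recently been announced [20]; we use the UGC only where stated.

For MaxECC, the best ratios stated in the ECC literature are $(r+1)(e/2)^r$ in general and $405/154$ for graphs [12]. The threshold follows by connecting the problem to results from two other areas [1, 11]. We claim only the connection.

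**Theorem 3.** For every $r\ge2$, MaxECC in rank $r$ has a randomized $r$-approximation, and every smaller constant ratio is NP-hard.

As usual, we ignore the arbitrarily small error incurred in solving semidefinite programs.

## 2. Independent sets

Throughout this section, $H$ is a graph on $n$ vertices, $0<p\le1$, and there are vectors $z_v$ with
$$\|z_v\|\le1\ \text{ for all } v,\qquad \langle z_u,z_v\rangle\le-p\ \text{ for all edges } uv. \tag{2}$$
For an arbitrary vertex set $I$, let $e(I)$ be the number of edges inside $I$. For $0<\lambda<1$ define
$$\theta=1-\lambda^p,\qquad W_\lambda(I)=\lambda^{|I|}\theta^{e(I)}.$$
For small $\lambda$, edges are only mildly penalized. As $\lambda\to1$, they become forbidden. We show that the total weight does not decrease along this path, and that simulated annealing can follow the path with negligible loss.

Deducing large independent sets from entropy goes back to Shearer [23]. The second-moment computation below is related to Bochner-type identities for Glauber dynamics [10]. Using entropy dissipation in place of mixing is an idea of Liu, Mohanty, Raghavendra, Rajaraman and Wu [18].

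### 2.1 The key inequality

Let
$$g_\lambda(I)=\frac{\partial\ln W_\lambda(I)}{\partial\ln\lambda}=|I|-p\,\frac{1-\theta}{\theta}\,e(I),\qquad q_v(I)=\lambda\theta^{|N(v)\cap I|}\in(0,1].$$
For a probability distribution $\nu$ on vertex sets and a set $J\not\ni v$, put
$$\delta_v(J)=\nu(J+v)-q_v(J)\nu(J),\qquad D_v=\sum_{J\not\ni v}|\delta_v(J)|,\qquad D=\sum_vD_v.$$
If $\nu$ is proportional to $W_\lambda$, then $D=0$.

**Lemma 4.** Every distribution $\nu$ satisfies $\mathbb E_\nu\, g_\lambda\ge-nD/(2\theta)$.

*Proof.* Define $R_v(I)=1$ if $v\in I$, and $R_v(I)=-q_v(I)$ otherwise. For all $u$ and $v$,
$$\mathbb E_\nu[R_uR_v]=\sum_{J\not\ni u}\nu(J+u)\big(R_v(J+u)-R_v(J)\big)+\sum_{J\not\ni u}\delta_u(J)R_v(J).$$
The second sum has absolute value at most $D_u$. For the first sum there are three cases.

- If $u=v$, the difference in parentheses is $1+q_u(J)$. So the sum lies between $0$ and $2\Pr[u\in I]$.
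- If $u$ and $v$ are distinct and nonadjacent, the sum is $0$.
- If $uv$ is an edge, the difference is $0$ when $v\in J$, and it is $\frac{1-\theta}{\theta}q_v(J+u)$ when $v\notin J$. In the latter case, $q_v(J+u)\nu(J+u)=\nu(J+u+v)-\delta_v(J+u)$. So the sum is within $\frac{1-\theta}\theta D_v$ of $\frac{1-\theta}\theta\Pr[u,v\in I]$.

Multiply by $\langle z_u,z_v\rangle$ and sum over ordered pairs. By (2),
$$0\le\mathbb E_\nu\Big\|\sum_vR_vz_v\Big\|^2\le2\,\mathbb E_\nu|I|-2p\frac{1-\theta}\theta\,\mathbb E_\nu e(I)+nD+\frac{1-\theta}{\theta}nD .$$
The right side equals $2\,\mathbb E_\nu g_\lambda+nD/\theta$. ∎

Taking $\nu\propto W_\lambda$ shows that $\sum_IW_\lambda(I)$ is nondecreasing in $\lambda$. Comparing with the limit $\lambda\to1$ gives the following inequality.

**Corollary 5.** For every $0<\lambda<1$, the number of independent sets of $H$ is at least $\sum_{I}\lambda^{|I|}(1-\lambda^p)^{e(I)}$.

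### 2.2 Simulated annealing

Write $L=\ln d$ and $\beta(p)=-\ln(1-d^{-p/4})$.

**Proposition 6.** Let $d$ exceed a suitable absolute constant, and let $L^{-2}\le p\le1$. Suppose $H$ satisfies (2) and has at most $dn$ edges. Then in time $\mathrm{poly}(n,d)$ one can find an independent set of expected size at least
$$\frac{nL}{128\,\beta(p)\,d}.$$

*Proof.* Write $\beta=\beta(p)$, and note that $d^{-1/4}\le\beta\le\ln(8L)$. Set
$$\lambda_0=d^{-1/4},\qquad \lambda_1=(1-1/d)^{1/p},\qquad m=\frac{L}{8\beta d}\le d^{-1/2}.$$
For large $d$ we have $\lambda_0<\lambda_1$. On $[\lambda_0,\lambda_1]$ we have $\theta\ge1/d$. Let $N=\max(n,d)$, $T=N^{12}$, and $h=\ln(\lambda_1/\lambda_0)/T\le N/T$.

The algorithm is as follows.

1. Set $\lambda=\lambda_0$, and put each vertex in $I$ independently with probability $m$.
2. Repeat $T$ times. Choose a uniformly random vertex $v$ and resample it, placing it in $I$ with probability $q_v(I)/(1+q_v(I))$. Then multiply $\lambda$ by $e^h$.
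3. Delete one endpoint of each edge inside $I$.

We track the free energy of the law $\nu$ of $I$,
$$\mathcal F_\lambda(\nu)=\mathrm{Ent}(\nu)+\mathbb E_\nu\ln W_\lambda(I),$$
where $\mathrm{Ent}$ is Shannon entropy in nats.

*The start.* The initial entropy is at least $nm\ln(1/m)\ge nmL/2$. So initially
$$\mathcal F\ge \frac{nmL}2-\frac{nmL}4-\beta m^2dn=\frac{nmL}8=\frac{nL^2}{64\beta d}. \tag{3}$$

*One step.* Let $\nu_v$ be the law obtained from $\nu$ by resampling $v$, and let $\nu'=\frac1n\sum_v\nu_v$. The total variation distance between $\nu$ and $\nu_v$ is
$$\sum_{J\not\ni v}\frac{|\delta_v(J)|}{1+q_v(J)}\in[D_v/2,\ D_v].$$
The chain rule for relative entropy and Pinsker's inequality give
$$\mathcal F_\lambda(\nu_v)-\mathcal F_\lambda(\nu)=\mathrm{KL}(\nu\,\|\,\nu_v)\ge D_v^2/2 .$$
By concavity of $\mathcal F_\lambda$ and Cauchy–Schwarz,
$$\mathcal F_\lambda(\nu')\ge\mathcal F_\lambda(\nu)+\frac{D^2}{2N^2}.$$

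The function $g_\lambda$ takes values in an interval of length at most $N^3$, and $\nu'$ is within total variation distance $D$ of $\nu$. Lemma 4 therefore gives
$$\mathbb E_{\nu'}g_\lambda\ge-ndD/2-N^3D\ge-2N^3D.$$
The second derivative of $\ln W_\lambda(I)$ with respect to $\ln\lambda$ is $-p^2(1-\theta)\theta^{-2}e(I)\ge-N^4$. By Taylor's theorem, and then minimizing over $D$,
$$\mathcal F_{\lambda e^h}(\nu')-\mathcal F_\lambda(\nu)\ge\frac{D^2}{2N^2}-2hN^3D-h^2N^4\ge-3h^2N^8 .$$
The total loss over all $T$ steps is at most $3N^{10}/T\le n/d$.

*The end.* At $\lambda_1$ we have $\ln W_{\lambda_1}(I)\le-L\,e(I)$. By Jensen's inequality, every $\nu$ satisfies
$$\mathrm{Ent}(\nu)-L\,\mathbb E_\nu|I|\le\ln\sum_Id^{-|I|}\le n/d .$$
Hence the final law satisfies $\mathcal F\le L\,\mathbb E[\,|I|-e(I)]+n/d$. Together with (3), this gives
$$\mathbb E[\,|I|-e(I)]\ge\frac{nL}{64\beta d}-\frac{2n}{dL}\ge\frac{nL}{128\beta d}$$
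for large $d$. Step 3 leaves at least $|I|-e(I)$ vertices. ∎

The algorithm never uses the vectors $z_v$. Only their existence matters.

### 2.3 Proof of Theorem 1

The heaviest class of a greedy $(d+1)$-coloring has weight at least $w(V)/(d+1)$. We may therefore assume that $d$ is large.

Scale the weights so that the largest is $2|V|$. Delete the vertices of weight below 1, and round the other weights down to powers of two. This decreases $\vartheta$ by a factor of at most 4. Solve (1) for the new weights, and let $X=\sum_vw_vx_v$. If $X\le2w(V)/L^2$, the greedy coloring already suffices, so assume otherwise.

*Choosing a level.* Let $S_p=\{v:x_v\ge p\}$. Then
$$\int_{L^{-2}}^1w(S_p)\,dp\ge X-\frac{w(V)}{L^2}\ge\frac X2,\qquad \int_0^\infty\beta(p)\,dp=\frac4L\cdot\frac{\pi^2}6<\frac7L .$$
So some $p\in[L^{-2},1]$ satisfies
$$w(S_p)/\beta(p)\ge XL/14 .$$
Since $\beta$ is decreasing, such a $p$ can be found among the values $x_v$.

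For $v\in S_p$, let $z_v=(a_v-x_va_0)/\sqrt{x_v}$. Then $\|z_v\|^2=1-x_v$, and on edges $\langle z_u,z_v\rangle=-\sqrt{x_ux_v}\le-p$.

*Removing the weights.* Let $H$ have vertices $(v,i)$ for $v\in S_p$ and $i\in\mathbb Z/w_v\mathbb Z$. Join $(u,i)$ to $(v,j)$ when $uv\in E$ and $i\equiv j\pmod{\min(w_u,w_v)}$.

The graph $H$ has $n=w(S_p)\le2|V|^2$ vertices. An edge $uv$ of $G[S_p]$ gives rise to $\max(w_u,w_v)\le w_u+w_v$ edges, so $H$ has at most $dn$ edges. Assigning $z_v$ to every copy of $v$ shows that $H$ satisfies (2). Proposition 6 now gives an independent set $I$ of $H$ with
$$\mathbb E|I|\ge \frac{XL^2}{1792\,d}.$$

Finally, choose $j$ uniformly modulo $\max_vw_v$, and output $\{v:(v,\ j\bmod w_v)\in I\}$. This set is independent in $G$. Given $I$, its expected weight is exactly $|I|$. ∎

## 3. Algorithms for MinECC

We use a semidefinite relaxation with a unit vector $a_0$, a vector $a_{v,c}$ for each node and color, and a vector $a_e$ for each edge. The constraints are:

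- For each node $v$, the vectors $a_{v,c}$ are pairwise orthogonal and sum to $a_0$.
- For $v\in e$, the product $\langle a_e,a_{v,c}\rangle$ equals $\|a_e\|^2$ if $e$ requires color $c$ at $v$, and equals $0$ otherwise.

Put $x_{v,c}=\|a_{v,c}\|^2$ and $y_e=\|a_e\|^2$, and minimize $\sum_ew_e(1-y_e)$. The constraints imply that $\sum_cx_{v,c}=1$ and $\langle a_0,a_e\rangle=y_e$. They also imply that $y_e\le x_{v,c}$ whenever $e$ requires $c$ at $v$.

Fix an edge $e$, and write $y=y_e$ and $\rho=y/(1-y)$. The *ratio* of a rounding on $e$ is
$$\Pr[e\text{ violated}]/(1-y)=(1+\rho)\Pr[e\text{ violated}].$$
It suffices to bound this ratio on every edge. Both roundings below always satisfy edges with $y=1$.

### 3.1 Gaussian rounding

This rounding allows an edge to require different colors at different nodes. It therefore also covers MIN $r$-SAT, since a clause is satisfied exactly when the conjunction of its negated literals is violated.

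Fix $\kappa>0$. Let $\Gamma=\kappa a_0+g$, where $g$ is a standard Gaussian vector orthogonal to $a_0$. At a node $v$, let $c_1$ and $c_2$ be the colors with the largest and second largest $x_{v,c}$.

- If $x_{v,c_1}\ge2/3$, choose $c_1$.
- Otherwise, choose $c_1$ if $\langle \Gamma,2a_{v,c_1}-a_0\rangle>0$, and $c_2$ if not.

Edges with $y\ge2/3$ are always satisfied, so the ratio never exceeds 3.

**Lemma 7.** If $1/3<y<2/3$, then for every $m>0$,
$$\Pr[e\text{ satisfied}]\ge\bar\Phi\left(\frac{\kappa(1-\rho)+m^2/\kappa}{2\sqrt\rho}\right)-re^{-m^2/2}.$$

*Proof.* Let $u=(a_e-ya_0)/\sqrt{y(1-y)}$, a unit vector orthogonal to $a_0$, and let $X=\langle g,u\rangle$.

Since $y>1/3$, the color required at $v\in e$ is $c_1$ or $c_2$. If $x_{v,c_1}\ge2/3$, it is $c_1$, and $v$ receives it. Otherwise $v$ receives it whenever $\langle \Gamma,n\rangle>0$, where $n=\pm(2a_{v,c_1}-a_0)$, with the plus sign if $c_1$ is required.

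For either sign, $\|n\|=1$ and $\langle n,a_e\rangle=y$. Put $b=\langle n,a_0\rangle\in(-1,1)$. Then $\langle n,u\rangle=(1-b)\sqrt\rho$. The component of $n$ orthogonal to $a_0$ and $u$ has length $(1-b)s$, where $s^2=\frac{1+b}{1-b}-\rho$. Since $\frac b{1-b}=\frac{s^2+\rho-1}2$,
$$\frac{\langle \Gamma,n\rangle}{1-b}=\sqrt\rho\,X-\frac{\kappa(1-\rho)}2+\frac{\kappa s^2}2+sZ_v,$$
where $Z_v$ is standard normal. If $Z_v\ge-m$, the last two terms sum to at least $-m^2/(2\kappa)$. A union bound over $v\in e$ finishes the proof. ∎

**The algorithm in Theorem 2(a).** Write $\Lambda=\ln r$ and $\Delta=\Delta_r$. The minimizer $t$ in the definition of $\Delta$ satisfies $2\varphi(t)=t/\Lambda$. Hence
$$t^2/2=\ln\Lambda-\tfrac12\ln\ln\Lambda-\tfrac12\ln\pi+o(1),\qquad 2\bar\Phi(t)=(1+o(1))/\Lambda .$$
This proves the expansion of $\Delta_r$ stated in the introduction, and shows that $\Delta\sim t^2/(2\Lambda)$.

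Take $m^2=2\Lambda+4\ln\Lambda=2\Lambda(1+O(\Delta))$ and $\kappa=m^2/t$. Put $\delta=1-\rho$. If $\delta\ge\Delta$, the ratio is at most $1+\rho\le2-\Delta$. If $y\ge2/3$, it is zero. In the remaining range, Lemma 7 bounds the ratio by
$$(2-\delta)\big(1-\bar\Phi(T)+\Lambda^{-2}\big),\qquad T=\frac{\kappa\delta+t}{2\sqrt\rho}.$$

If $T\le0$, this is at most $3(\frac12+\Lambda^{-2})<2-\Delta$.

If $T>0$, then $\delta>-t^2/m^2\ge-\Delta$. So $|\delta|\le\Delta$ and $T=O(t)$, and
$$\delta=\frac{2\sqrt\rho\,Tt-t^2}{m^2}=\frac{2Tt-t^2}{2\Lambda}+O(\Delta^2).$$
Since $\bar\Phi$ is convex on $[0,\infty)$,
$$2\bar\Phi(T)\ge2\bar\Phi(t)-\frac t\Lambda(T-t)=\Delta-\frac{2Tt-t^2}{2\Lambda}\ge\Delta-\delta-O(\Delta^2).$$
The ratio is therefore at most $(2-\delta)\big(1-\frac{\Delta-\delta}2\big)+O(\Delta^2)=2-\Delta+O(\Delta^2)$. ∎

### 3.2 Exponential clocks

The second rounding is a variant of those in [15, 9]. Fix $\gamma\ge1$, and draw an independent mean-one exponential variable $E_c$ for each color. Node $v$ takes the color that minimizes $E_c/x_{v,c}^\gamma$.

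Suppose $e$ has color $c$. For $j\ne c$, put $M_j=\max_{v\in e}x_{v,j}^\gamma$. Then $\sum_{j\ne c}M_j\le r(1-y)^\gamma$. The edge is satisfied if $E_c/y^\gamma<E_j/M_j$ for all $j\ne c$. Therefore
$$\Pr[e\text{ satisfied}]\ge\frac{y^\gamma}{y^\gamma+r(1-y)^\gamma}. \tag{4}$$

**Proof of Theorem 2(b).** Take $\gamma=(r+1)/2$. By (4), the ratio of the clocks is at most $r(1+\rho)/(r+\rho^\gamma)$. Bernoulli's inequality gives $r+\rho^\gamma\ge\gamma(1+\rho)$, with equality only at $\rho=1$. So the ratio is at most $2r/(r+1)$, which is Veldt's bound.

The function $r(1+\rho)/(r+\rho^\gamma)$ is continuous and tends to $0$ as $\rho\to\infty$. Outside any neighborhood of $\rho=1$, it is therefore bounded away from $2r/(r+1)$.

Now apply Lemma 7, choosing first $m$ and then $\kappa$ large. The Gaussian rounding then has ratio at most $1.1<2r/(r+1)$ on some neighborhood of $\rho=1$, and at most 3 everywhere.

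Use the Gaussian rounding with a sufficiently small positive probability, and the clocks otherwise. The ratio of this mixture is uniformly below $2r/(r+1)$. ∎

## 4. Hardness of MinECC

We use two published results. For a function $f$ on a product space, $\mathrm{Inf}_j(f)$ denotes the expected variance of $f$ in coordinate $j$ given the other coordinates.

**Fact A** (Mossel [19], Theorem 1.14 and Proposition 1.15). Fix a distribution with full support on pairs of bits, with correlation $\sigma\in[0,1)$. For every $\eta>0$ there is a $\tau>0$ with the following property. Let $(h,z)$ consist of any number of independent copies of the pair. Let $f_1,f_2$ be $[0,1]$-valued, with $\mathbb Ef_1(h)=\bar\Phi(a)$, $\mathbb Ef_2(z)=\Phi(b)$ and $\max_j\mathrm{Inf}_j(f_2)\le\tau$. Then
$$\mathbb E f_1(h)f_2(z)\ge\Pr[X>a,\ Y<b]-\eta,$$
where $X,Y$ are standard normals with correlation $\sigma$.

**Fact B** (Borell [8]). Let $X,X'$ be standard normals with nonpositive correlation. If $\psi:\mathbb R\to[0,1]$ has $\mathbb E\psi(X)=\bar\Phi(a)$, then $\mathbb E\psi(X)\psi(X')\ge\Pr[X>a,\ X'>a]$.

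A unique game consists of a left-regular bipartite graph on $(U,W)$ with a bijection $\pi_{uw}:[R]\to[R]$ on each edge. A labeling $\ell$ satisfies $uw$ if $\ell(u)=\pi_{uw}(\ell(w))$. The UGC states that for every $\xi>0$ there is an $R$ for which it is NP-hard to distinguish value at least $1-\xi$ from value at most $\xi$.

For independent standard normals $X,Z_1,\dots,Z_r$, define
$$P_r(\rho)=\Pr\big[\sqrt\rho\,X+\sqrt{1-\rho}\,Z_i>0\text{ for all }i\big].$$

**Proposition 8.** Assume the UGC. Let $r\ge2$, $\frac12\le\rho<1$ and $\varepsilon>0$. For rank-$r$ instances of total weight 1, it is NP-hard to distinguish between the following cases:

- some coloring satisfies weight at least $\frac\rho{1+\rho}-\varepsilon$;
- every coloring satisfies weight at most $P_r(\rho)+\varepsilon$.

This holds even when each node lies in edges of at most two colors.

*Proof.* Take $k$ large and $\eta$ small. Fix a pair $(h,z)\in\{0,1\}\times\{\pm1\}$ such that $z$ is uniform, $\Pr[z=-1\mid h=1]=\eta$, and $y=\Pr[h=1]$ solves $(1-2\eta)^2y/(1-y)=\rho$. For small $\eta$ this pair exists, has full support and has correlation $\sqrt\rho$. Also $y\ge\rho/(1+\rho)$. Let $\tau$ be given by Fact A, and take $\xi$ much smaller still.

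*Construction.* The nodes are symbols $[c,c',w,z]$ with $c\ne c'$ in $[k]$, $w\in W$ and $z\in\{\pm1\}^R$, subject to the identification
$$[c,c',w,z]=[c',c,w,-z].$$
The weight of an edge is its probability in the following experiment. Choose $u\in U$ and $c\in[k]$ uniformly. Choose $h\in\{0,1\}^R$ with independent coordinates of mean $y$. Then, independently for $i=1,\dots,r$:

1. Choose a uniform neighbor $w_i$ of $u$ and a uniform color $c_i\ne c$.
2. Draw $z^i$ coordinatewise from the law of $z$ given $h$.
3. Rerandomize each coordinate of $z^i$ with probability $\eta$.

The edge has color $c$ and nodes $[c,c_i,w_i,z^i\circ\pi_{uw_i}]$.

*Completeness.* Given a labeling $\ell$ of value at least $1-\xi$, color $[c,c',w,z]$ with $c$ if $z_{\ell(w)}=1$, and with $c'$ otherwise. This respects the identification, and it satisfies weight at least $y-2r\eta-r\xi$.

*Soundness.* Suppose the game has value at most $\xi$, and fix a coloring. Let $f_{w,c,c'}(z)$ be the probability that $[c,c',w,\tilde z]$ has color $c$, where $\tilde z$ is obtained from $z$ as in step 3. Because of this noise, the influences of $f_{w,c,c'}$ sum to at most $1/\eta$. For fixed $u$, put
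$$f_{cc'}(z)=\mathbb E_{w\sim u}f_{w,c,c'}(z\circ\pi_{uw}),\qquad F(c,h)=\mathbb E_{c'\ne c}\,\mathbb E[f_{cc'}(z)\mid h].$$
The satisfied weight is $\mathbb E_u\mathbb E_{c,h}F^r$. The identification of nodes gives $\mathbb Ef_{cc'}+\mathbb Ef_{c'c}\le1$.

Call $u$ *bad* if some $f_{cc'}$ has a coordinate of influence above $\tau$, and label $u$ with such a coordinate. For each $w$, list the coordinates that have influence at least $\tau/2$ on some $f_{w,c,c'}$. The list has at most $2k^2/(\eta\tau)$ entries. Label $w$ with a random entry.

By convexity of influences, at least a $\tau/2$ fraction of the neighbors of a bad $u$ have the matching label in their list. So the fraction of bad $u$ is at most $4k^2\xi/(\eta\tau^2)\le\eta$.

Fix a vertex $u$ that is not bad. Let $A\subseteq[k]\times\{0,1\}^R$ have probability $\bar\Phi(a)$, and let its slices $A_c$ have probabilities $\bar\Phi(a_c)$. For independent standard normals $Y$ and $Z$, put
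$$X=\sqrt\rho\,Y+\sqrt{1-\rho}\,Z,\qquad X'=-\sqrt\rho\,Y+\sqrt{1-\rho}\,Z .$$
Given $c\ne c'$, choose $b$ with $\Phi(b)=1-\mathbb Ef_{cc'}$. Then $1-\mathbb Ef_{c'c}\ge\Phi(-b)$. Apply Fact A with the pairs $(X,Y)$ and $(X',-Y)$:
$$\begin{aligned}\mathbb E[1_{A_c}(1-f_{cc'})]+\mathbb E[1_{A_{c'}}(1-f_{c'c})]&\ge\Pr[X>a_c,\,Y<b]+\Pr[X'>a_{c'},\,Y>b]-2\eta\\&\ge\Pr[X>a_c,\ X'>a_{c'}]-2\eta .\end{aligned}\tag{5}$$

Average over $c\ne c'$. With $\psi(x)=\Pr_c[x>a_c]$, we get
$$2\,\mathbb E[1_A(1-F)]\ge\mathbb E\psi(X)\psi(X')-2\eta-1/k .$$
The correlation of $X$ and $X'$ is $1-2\rho\le0$. By Fact B,
$$\mathbb E\psi(X)\psi(X')\ge\Pr[X>a,\ X'>a]=2\Pr[X>a,\ Y<0].$$
Put $F^*=\Pr[Y>0\mid X]$ and $\eta'=\eta+1/k$. We have shown that
$$\mathbb E[1_AF]\le\mathbb E[1_{X>a}F^*]+\eta'.$$

Taking $A=\{F>s\}$ gives $\mathbb E(F-s)_+\le\mathbb E(F^*-s)_++\eta'$ for every $s\in[0,1]$. For $x\in[0,1]$ we have $x^r=\int_0^1r(r-1)s^{r-2}(x-s)_+\,ds$. Hence
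$$\mathbb EF^r\le\mathbb E(F^*)^r+r\eta'=P_r(\rho)+r\eta'.$$
The satisfied weight is therefore at most $P_r(\rho)+r\eta'+\eta$. ∎

**The hardness in Theorem 2(a).** By Proposition 8, every ratio below $(1+\rho)(1-P_r(\rho))$ is hard. Each node has only two useful colors, so the same instances give the same hardness for MIN $r$-SAT.

Keep $\Lambda$, $t$ and $\Delta$ from Section 3.1. Now put $m^2=2\Lambda-4\ln\Lambda$ and $\rho=1/(1+t^2/m^2)$. For large $r$,
$$\Pr[Z_i\ge-m\text{ for all }i]\le e^{-r\bar\Phi(m)}\le1/r .$$
If some $Z_i<-m$, the event defining $P_r(\rho)$ forces $X>t$. Thus $P_r(\rho)\le\bar\Phi(t)+1/r$, and
$$(1+\rho)(1-P_r(\rho))\ge2-\frac{t^2}{m^2}-2\bar\Phi(t)-\frac2r\ge2-\Delta-O(\Delta^2).$$
This completes the proof of Theorem 2(a). ∎

**Proof of Theorem 2(c).** Use the same construction with $k$ fixed and $\rho$ close to 1. Fix a small $\zeta>0$, and let $\bar\Phi(a^*)=\zeta$. Choose $\gamma>0$ with $(k^2+2)\gamma<\Pr[X>a^*,\ X'>a^*]$, and require $\eta\le\gamma$.

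For a vertex $u$ that is not bad, take $A=\{F\ge1-\gamma\}$. Then $\mathbb E[1_A(1-F)]\le\gamma$, so the left side of (5) is at most $k^2\gamma$ for every pair of colors. Hence at most one slice $A_c$ has probability at least $\zeta$. It follows that
$$\mathbb EF^r\le1/k+\zeta+(1-\gamma)^r.$$
Take $r$ large and then $\eta$ small. The hardness ratio approaches $(1+\rho)(1-1/k-\zeta)$, which can be made arbitrarily close to $2-2/k$. ∎

## 5. MaxECC

**Proof of Theorem 3.** With $\gamma=1$, inequality (4) gives $\Pr[e\text{ satisfied}]\ge y_e/r$, and hence an $r$-approximation. MaxECC is welfare maximization with rank-$r$ positive hypergraph valuations, with colors as bidders. In that setting the ratio $r$ is due to Abraham, Babaioff, Dughmi and Roughgarden [1].

For hardness, consider the following problem. Given sets $S_1,\dots,S_k$ covering $V$, assign each element to a set containing it so as to maximize $\sum_in_i^r$, where $n_i$ is the number of elements assigned to $S_i$. Cardinal and Dumeunier [11], using the reduction of [13], proved that every ratio below $r$ is NP-hard. (This is their maximum $p$-mean set cover with $p=r-1$, with the objective raised to the power $p$.)

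For each $i$ and each tuple in $S_i^r$, create an edge of color $i$ and weight 1 on the elements of the tuple. Every node may be assumed to take the color of a set containing it. The satisfied weight is then exactly $\sum_in_i^r$. ∎

## 6. What remains open

We have not determined the best constant in Theorem 1, and our bound on its running time is a large polynomial. The exact threshold of MinECC for small $r$ also remains open. For graphs, Theorem 2(b) shows that it is strictly below $4/3$.
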